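\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Mod}{mod}

\title{Proper Quasiregular Images of the Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a domain in $\R^3$ is the image of the ball under a proper quasiregular map if and only if it is the image of the ball under a quasiconformal map. Every proper quasiregular map of the three-dimensional ball is therefore a quasiregular self-map of the ball followed by a quasiconformal homeomorphism. The proof extends the fibers of the map to the boundary sphere, where, after a change of coordinates, they are the fibers of a rational function. In even dimensions $n\ge4$, the same extension shows that the branch set of a non-injective proper quasiregular map accumulates on a boundary set of positive length. This strengthens the recent solution of the quasiregular form of Vuorinen's question.
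\end{abstract}

\section{Introduction}

A basic question about any class of mappings is which domains they can produce from a ball. In the plane, the Riemann mapping theorem answers it for conformal maps, and allowing branching changes nothing: every proper holomorphic map of the disc is a finite Blaschke product followed by a conformal map.\footnote{Throughout, a map is called proper if it is proper as a map onto its image.}\medskip

In space, topology no longer decides the matter. Many domains homeomorphic to a ball, such as the slab between two parallel planes, are not quasiconformal images of it (Gehring and V\"ais\"al\"a, 1965). Quasiregular maps, the non-injective counterparts of quasiconformal maps, are far more flexible, and their branch sets may be knotted or wild. One might expect them to reach new domains. Describing the images of the ball under proper quasiregular maps is the \emph{mapping problem} taken up by Huang, Rasila and Wang (2012).\footnote{Following V\"ais\"al\"a (1966) and Vuorinen (1976), they speak of \emph{closed} quasiregular maps. For discrete open maps, closedness and properness are equivalent.}\medskip

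We prove that in dimension three no new domains arise. The proper quasiregular images of the ball are exactly its quasiconformal images, and the planar factorization survives. Our main observation is that although the map need not extend to the boundary sphere, the relation of \emph{having the same image} always does. The branch set may be complicated inside the ball, but on the sphere this relation is very simple.

\begin{example}\label{ex:winding}
Consider the winding map $w(re^{i\theta},x_3)=(re^{di\theta},x_3)$, $d\ge2$, of the unit ball onto itself. Let $h$ be any quasiconformal map of the ball, and put $f=h\circ w$. The image of $f$ may have a boundary which is not locally connected, in which case $f$ has no continuous extension to the sphere.\medskip

The fibers of $f$, however, do not depend on $h$. They are the orbits of a rotation, and on the sphere they become the fibers of $z\mapsto z^d$. They collapse only at the two poles, which are the points where the branch set reaches the boundary.\hfill$\blacksquare$
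\end{example}

Our first results show that this picture is general. In every dimension, the fibers extend continuously to the sphere, and they collapse exactly where the branch set accumulates. In dimension three, the boundary fibers are those of a rational function, up to a quasiconformal change of coordinates. In particular, the branch set of a map of degree $d$ accumulates at no more than $2d-2$ boundary points.\medskip

We then use this to parametrize the image. Away from finitely many radii of the ball, local inverses of the boundary map yield quasiconformal parametrizations which can be patched together. The tubes that remain are filled in by three-dimensional topology, with uniform control at all scales.\medskip

Finally, we turn to injectivity. Zhong (2026) recently completed the proof that a proper quasiregular map of the ball with compact branch set is injective when $n\ge3$. We show that in even dimensions it suffices for the branch set to accumulate on a boundary set of zero length. In dimension four this threshold is sharp.\medskip

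Section~\ref{sec:setting} fixes the setting. Section~\ref{sec:fibers} describes the boundary behavior of fibers, Section~\ref{sec:mapping} treats the mapping problem, and Section~\ref{sec:even} concerns even dimensions. Earlier work, including the techniques we borrow, is discussed in Section~\ref{sec:lit}, and open questions in Section~\ref{sec:conc}. All proofs are in the appendix.

\section{Proper Quasiregular Maps}\label{sec:setting}

Let $\B$ be the open unit ball of $\R^n$, $n\ge3$, and $\Sp$ its boundary. A non-constant continuous map $f:\B\to\R^n$ is \textbf{quasiregular} if it belongs to $W^{1,n}_{\mathrm{loc}}$ and, for some constant $K$,
\[
\|Df(x)\|^n\le K\det Df(x)\quad\text{for almost every }x.
\]
An injective quasiregular map is \textbf{quasiconformal}, and the image of $\B$ under such a map is a \textbf{quasiball}. We write $Y=f(\B)$, and say that $f$ is \textbf{proper} if compact subsets of $Y$ have compact preimages.\medskip

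By Reshetnyak's theorem, quasiregular maps are discrete, open and sense-preserving. The \textbf{branch set} $B_f$ consists of the points at which $f$ is not locally injective, or equivalently at which its local index exceeds one. If $f$ is proper, every point of $Y$ has the same finite number $d$ of preimages, counted according to local index. This number is the \textbf{degree} of $f$.\footnote{See Rickman (1993, Section I.4) and V\"ais\"al\"a (1966, Theorem 5.5).}

\section{The Geometry of Fibers}\label{sec:fibers}

Let $f$ be proper and quasiregular, of degree $d$. Its \textbf{fiber map} assigns to $x\in\B$ the unordered $d$-tuple
\[
F(x)=f^{-1}(f(x)),
\]
each point being repeated according to its local index. The distance between two unordered tuples is $\min_\sigma\max_i|x_i-x'_{\sigma(i)}|$, where $\sigma$ runs over permutations. We write $m(x)$ for the number of times that $x$ occurs in $F(x)$.

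\begin{theorem}\label{thm:fibers}
Let $f$ be a proper quasiregular map of $\B$, $n\ge3$.
\begin{itemize}
\item[(i)] The fiber map extends continuously to $\overline\B$. For $b\in\Sp$, the tuple $F(b)$ contains $b$ and lies in $\Sp$, and $F(b')=F(b)$ for each entry $b'$ of $F(b)$.
\item[(ii)] A point $b\in\Sp$ satisfies $m(b)\ge2$ if and only if $b\in\overline{B_f}$.
\end{itemize}
\end{theorem}

Part (ii) says that sheets of $f$ cannot merge on the sphere unless branching forces them to. If they did, they would be permuted by a finite group acting freely inside the ball and fixing a boundary point. Smith theory forbids such an action.\medskip

When $n=3$, we identify $\Sp$ with the Riemann sphere, and the boundary fibers can be described completely.

\begin{theorem}\label{thm:rational}
Let $n=3$, and let $f$ be a proper quasiregular map of $\B$ of degree $d$. There are a quasiconformal homeomorphism $\Psi:\B\to\B$ and a rational function $R$ of degree $d$ such that the fiber map of $f\circ\Psi$ sends each $b\in\Sp$ to $R^{-1}(R(b))$, counted with multiplicity. Consequently,
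\[
\sum_{b\in\Sp}\big(m(b)-1\big)=2d-2.
\]
If $d\ge2$, then $\overline{B_f}\cap\Sp$ has at least $2$ and at most $2d-2$ points.
\end{theorem}

The lower bound is attained in Example~\ref{ex:winding}. The upper bound is attained by the model map $\beta$ of Appendix~\ref{app:mapping}, when it is built from a rational function with simple critical points.

\section{The Mapping Problem}\label{sec:mapping}

We can now state our main result.

\begin{theorem}\label{thm:main}
A domain $Y\subseteq\R^3$ is the image of $\B$ under a proper quasiregular map if and only if it is a quasiball.
\end{theorem}

No assumption is made on the boundary of $Y$ or on the branch set. Composing $f$ with the inverse of a quasiconformal parametrization of $Y$ gives the analogue of the planar factorization.

\begin{corollary}
In dimension three, every proper quasiregular map of $\B$ has the form $h\circ g$, where $g$ is a proper quasiregular map of $\B$ onto itself and $h$ is quasiconformal.
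\end{corollary}

Every obstruction to being a quasiball is thus an obstruction to being a proper quasiregular image of the ball. As the next example shows, properness is essential.

\begin{example}
The slab $Y=\R^2\times(0,1)$ is not a quasiball, so no proper quasiregular map takes $\B$ onto it. The bar $\R\times(0,1)^2$, on the other hand, is a quasiball. Take an infinite plane curve of curvature at most one which passes within $1/4$ of every point. Laying the strip $\R\times(0,1)$ along this curve gives a uniformly locally bi-Lipschitz map $g$ of the strip onto the plane. Then $(z,t)\mapsto(g(z),t)$ is a quasiregular map of the bar onto the slab.\hfill$\blacksquare$
\end{example}

The proof of Theorem~\ref{thm:main} has three steps. Let $\rho$ be the hyperbolic metric of $\B$, and $k$ the \textbf{quasihyperbolic metric} of $Y$, whose length element is $|dz|/\dist(z,\partial Y)$. A map $\pi:Y\to\B$, not necessarily continuous, is \textbf{quasi-isometric} if, for some $C$,
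\[
C^{-1}k(z,z')-C\le\rho(\pi z,\pi z')\le Ck(z,z')+C.
\]
We call $Y$ \textbf{uniformly simply connected} if for each $a$ there is an $a'$ such that every loop in a $k$-ball of radius $a$ contracts in the concentric ball of radius $a'$. The first step determines the large-scale geometry of the image.

\begin{proposition}\label{prop:coarse}
Let $n=3$, and let $f$ be proper and quasiregular with $d\ge2$. Then $Y\ne\R^3$, the complement of $Y$ in $\R^3\cup\{\infty\}$ is connected, $Y$ is uniformly simply connected, and there is a quasi-isometric map $\pi:Y\to\B$.
\end{proposition}

A \textbf{star} is a finite, non-empty union of radii of $\B$. Given $\pi$, a map $g$ from a subset of $\B$ into $Y$ is \textbf{controlled} if $\rho(\pi g(y),y)$ is bounded. The second step parametrizes the image outside a neighborhood of a star.

\begin{proposition}\label{prop:collar}
For the map $\pi$ constructed in Proposition~\ref{prop:coarse}, there are a star $X$, a number $r$, and a controlled quasiconformal embedding $\gamma:\{y\in\B:\rho(y,X)>r\}\to Y$.
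\end{proposition}

The radii of $X$ end at the critical values of the rational function in Theorem~\ref{thm:rational}. What remains is a compact core with finitely many infinite tubes. The last step fills these in, and makes no further use of $f$.

\begin{proposition}\label{prop:fill}
Every domain in $\R^3$ which satisfies the conclusions of Propositions~\ref{prop:coarse} and~\ref{prop:collar} is a quasiball.
\end{proposition}

\section{Beyond Dimension Three}\label{sec:even}

In higher dimensions we have no analogue of Theorem~\ref{thm:rational}. Still, Theorem~\ref{thm:fibers} limits how thinly the branch set can meet the sphere. We write $\mathcal H^s$ for Hausdorff measure.

\begin{theorem}\label{thm:even}
Let $n\ge4$ be even, and let $f$ be a proper quasiregular map of $\B$. If $\mathcal H^1(\overline{B_f}\cap\Sp)=0$, then $f$ is injective.
\end{theorem}

We prove that the hypothesis forces $B_f$ to be compact, and then apply the theorem of Zhong (2026).\footnote{This is the only place where we rely on the results of that preprint.}

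\begin{example}
For the winding map $w$ of the four-dimensional ball, $\overline{B_w}\cap\Sp$ is a circle. Hence zero length cannot be relaxed to finite length when $n=4$.\medskip

Nor is Theorem~\ref{thm:even} a topological fact. Let $\mu_r$, $0\le r<1$, be a path of M\"obius transformations of $\Sp$ which shrinks this circle to a point as $r\to1$, and put $u(rb)=r\mu_r(b)$. Then $w\circ u^{-1}$ is proper, discrete, open and non-injective, yet its branch set accumulates at a single point of $\Sp$.\hfill$\blacksquare$
\end{example}

\section{Related Literature}\label{sec:lit}

The systematic study of quasiballs in space goes back to Gehring and V\"ais\"al\"a (1965). Closed discrete open maps and their boundary behavior were studied by V\"ais\"al\"a (1966) and Vuorinen (1976), and the images of the ball under closed quasiregular maps by Huang, Rasila and Wang (2012). To our knowledge, it was not previously known whether these images form a larger class than the quasiballs.\medskip

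Vuorinen asked whether a proper discrete open map of the ball with compact branch set must be injective when $n\ge3$. The quasiregular version is Problem 7.66 in Hayman and Lingham (2019). Kauranen, Luisto and Tengvall (2022) gave a positive answer for $n=3$, and for maps without branching. Zhong (2026) did so for $n\ge5$, and for quasiregular maps when $n=4$. In the latter case he extends the deck transformations near the sphere to the boundary and applies Smith theory. Theorem~\ref{thm:fibers} replaces that step when the branch set is not compact and no such group is available.\medskip

Several of our arguments have earlier sources. The proof that the local covering in Theorem~\ref{thm:fibers}(ii) is regular is a local form of an argument of Zhong. Caradonna and Turansick (2026, Theorem 4) prove a global inverse theorem by using the fixed point theorem of Smith (1934) to exclude deck transformations of prime order; we use the same device at a boundary point. The use of torsion-free fundamental groups in Proposition~\ref{prop:coarse} is due to Kauranen, Luisto and Tengvall. The averaging in Lemma~\ref{lem:simple} is familiar from proofs of Newman's theorem (Dress, 1969), and invariant conformal structures from the theory of quasiconformal groups (Tukia, 1980).\medskip

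Proposition~\ref{prop:collar} is a scale-invariant form of the collar construction of Connelly (1971). Obtaining uniform bounds from finitely many models, as in Proposition~\ref{prop:fill}, goes back to Carleson (1974) and Tukia and V\"ais\"al\"a (1981). Theorem~\ref{thm:even} is a boundary counterpart of the lower bounds for branch sets in Martio and Rickman (1973), and working at a point of least multiplicity is a standard step in that subject.

\section{Conclusion}\label{sec:conc}

In dimension three, the mapping problem for proper quasiregular maps has the same answer as the problem for quasiconformal maps. The reason is that branching reaches the boundary at only finitely many points, and so can be confined to finitely many tubes.\medskip

Two questions remain. Our proof does not bound the dilatation of the parametrization in terms of $K$ and $d$ alone, since its constants depend on the rational function $R$. We also do not know whether Theorem~\ref{thm:main} holds in any dimension $n\ge4$, where both Theorem~\ref{thm:rational} and the three-dimensional topology are unavailable.

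\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Ahlfors, L. V. (1964). Extension of quasiconformal mappings from two to three dimensions. \emph{Proc. Nat. Acad. Sci. USA} 51.

Ahlfors, L. V. and L. Bers (1960). Riemann's mapping theorem for variable metrics. \emph{Ann. of Math.} 72.

Borel, A. (1960). \emph{Seminar on Transformation Groups}. Princeton University Press.

Bredon, G. E. (1960). Orientation in generalized manifolds and applications to the theory of transformation groups. \emph{Michigan Math. J.} 7.

Brown, M. (1960). A proof of the generalized Schoenflies theorem. \emph{Bull. Amer. Math. Soc.} 66.

Caradonna, P. and C. Turansick (2026). Identification in stochastic choice. arXiv preprint.

Carleson, L. (1974). The extension problem for quasiconformal mappings. In \emph{Contributions to Analysis}. Academic Press.

Connelly, R. (1971). A new proof of Brown's collaring theorem. \emph{Proc. Amer. Math. Soc.} 27.

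Dress, A. (1969). Newman's theorems on transformation groups. \emph{Topology} 8.

Edwards, R. D. and R. C. Kirby (1971). Deformations of spaces of imbeddings. \emph{Ann. of Math.} 93.

Gehring, F. W. and J. V\"ais\"al\"a (1965). The coefficients of quasiconformality of domains in space. \emph{Acta Math.} 114.

Hayman, W. K. and E. F. Lingham (2019). \emph{Research Problems in Function Theory}. Springer.

Huang, M., A. Rasila and X. Wang (2012). Mapping problems for quasiregular mappings. arXiv:1208.5236.

Kauranen, A., R. Luisto and V. Tengvall (2022). On proper branched coverings and a question of Vuorinen. \emph{Bull. Lond. Math. Soc.} 54; arXiv:1904.12645.

Martio, O. and S. Rickman (1973). Measure properties of the branch set and its image of quasiregular mappings. \emph{Ann. Acad. Sci. Fenn. A I} 541.

Martio, O., S. Rickman and J. V\"ais\"al\"a (1971). Topological and metric properties of quasiregular mappings. \emph{Ann. Acad. Sci. Fenn. A I} 488.

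Moise, E. E. (1977). \emph{Geometric Topology in Dimensions 2 and 3}. Springer.

Papakyriakopoulos, C. D. (1957). On Dehn's lemma and the asphericity of knots. \emph{Ann. of Math.} 66.

Rickman, S. (1993). \emph{Quasiregular Mappings}. Springer.

Smith, P. A. (1934). A theorem on fixed points for periodic transformations. \emph{Ann. of Math.} 35.

Tukia, P. (1980). On two-dimensional quasiconformal groups. \emph{Ann. Acad. Sci. Fenn. A I Math.} 5.

Tukia, P. and J. V\"ais\"al\"a (1981). Lipschitz and quasiconformal approximation and extension. \emph{Ann. Acad. Sci. Fenn. A I Math.} 6, 303--342.

V\"ais\"al\"a, J. (1966). Discrete open mappings on manifolds. \emph{Ann. Acad. Sci. Fenn. A I} 392.

V\"ais\"al\"a, J. (1971). \emph{Lectures on $n$-Dimensional Quasiconformal Mappings}. Springer.

Vuorinen, M. (1976). Exceptional sets and boundary behavior of quasiregular mappings in $n$-space. \emph{Ann. Acad. Sci. Fenn. A I Math. Dissertationes} 11.

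Vuorinen, M. (1988). \emph{Conformal Geometry and Quasiregular Mappings}. Springer.

Zhong, D. (2026). Compact branch sets and injectivity of proper branched coverings. arXiv:2611.11844.
\par}

\appendix

\section{Proofs}

\subsection{Definitions \& Preliminaries}

Throughout, $f$ is proper and quasiregular of degree $d$, and $K$ bounds its inner and outer dilatations. For $A\subseteq\B$ we put $\widehat A=f^{-1}(f(A))$. We write $B(x,s)$ for a Euclidean ball, $D(b,s)=\B\cap B(b,s)$, and $\Mod$ for the conformal modulus of a path family. We use the following known facts.

\begin{itemize}
\item[(F1)] \emph{Degree and lifting} (V\"ais\"al\"a, 1966; Rickman, 1993, I.4 and II.3). If $V\subseteq Y$ is a domain and $U$ a component of $f^{-1}(V)$, then $f:U\to V$ is proper and onto, and all points of $V$ have equally many preimages in $U$, counted with multiplicity. Every path in $Y$, defined on a closed or half-open interval, has a lift starting at any preimage of its initial point.

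\item[(F2)] \emph{Modulus} (Rickman, 1993, II.2 and II.8; Vuorinen, 1988, Section 5). For a path family $\Gamma$ in $\B$,
\[
\Mod f\Gamma\le K\Mod\Gamma\quad\text{and}\quad\Mod\Gamma\le Kd\Mod f\Gamma.
\]
The paths crossing a spherical shell with radii $s<r$ have modulus $\omega(\log(r/s))^{1-n}$, where $\omega$ is the area of $\Sp$. If $J,J'$ are non-degenerate continua in $G\in\{\B,\R^n\}$ with $\dist(J,J')\le a\min(\diam J,\diam J')$, then the paths joining them in $G$ have modulus at least $c(n,a)>0$. This is the \emph{Loewner bound}.

\item[(F3)] \emph{Quasiconformal maps} (V\"ais\"al\"a, 1971, Sections 19--21, 34, 35). A locally bounded sequence of $K$-quasiconformal embeddings of a domain subconverges to an embedding or a constant. A homeomorphism which is $K$-quasiconformal off a sphere is $K$-quasiconformal. A homeomorphism between relatively open subsets of $\overline\B$ which is $K$-quasiconformal in $\B$ is quasiconformal on $\Sp$, with dilatation bounded in terms of $n$ and $K$.

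\item[(F4)] \emph{The two-sphere.} A measurable ellipse field of bounded eccentricity is carried to circles by a quasiconformal homeomorphism (Ahlfors and Bers, 1960). Every quasiconformal homeomorphism of the two-sphere extends to one of the ball (Ahlfors, 1964). A continuous function which is holomorphic off its zero set is holomorphic (Rad\'o's theorem).

\item[(F5)] \emph{Three-manifolds} (Papakyriakopoulos, 1957; Moise, 1977; Brown, 1960). A domain in $\R^3$ has torsion-free fundamental group. If $\Delta$ is a closed disc, $W$ a three-manifold, and $\partial\Delta\times[-1,1]\to\partial W$ an embedding which is null-homotopic in $W$, then it extends to an embedding of $\Delta\times[-1,1]$ with no further points on $\partial W$ (Dehn's lemma). A bicollared two-sphere in $\R^3$ bounds a closed topological ball.

\item[(F6)] \emph{Deformation of embeddings} (Edwards and Kirby, 1971, Theorem 5.1). Let $O\subseteq\R^3$ be open and $Q\subset O$ compact. To each embedding $e:O\to\R^3$ near the inclusion, in the compact-open topology, one can assign a homeomorphism of $\R^3$ which agrees with $e$ on $Q$. It is supported in a fixed compact set, depends continuously on $e$, and is the identity when $e$ is the inclusion.

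\item[(F7)] \emph{Solid maps} (Tukia and V\"ais\"al\"a, 1981, Theorem 7.4). Let $n\ne4$. Suppose that a homeomorphism between proper subdomains of $\R^n$ and its inverse are uniformly continuous in the quasihyperbolic metrics. Then there is a homeomorphism between the two domains which is bi-Lipschitz in these metrics, and hence quasiconformal.

\item[(F8)] \emph{Fixed point sets} (Smith; see Borel, 1960, Chapter V, and Bredon, 1960). The fixed point set of a sense-preserving homeomorphism of prime period $p$ of an oriented manifold is locally connected, and each component is a mod $p$ cohomology manifold of even codimension.

\item[(F9)] \emph{Small sets} (Martio, Rickman and V\"ais\"al\"a, 1971, Lemma 3.3). Removing a relatively closed $\mathcal H^{l-2}$-null set from a domain in $\R^l$ preserves connectedness and simple connectedness.
\end{itemize}

\subsection{Boundary Results and Proofs}

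\begin{lemma}\label{lem:modulus}
Let $b\in\Sp$ and $0<s<r$. Suppose that $J'\subset\widehat{D(b,s)}$ and $J\subset\B$ are continua, and that $\widehat J$ misses $B(b,r)$. Then the paths joining $J'$ to $J$ in $\B$ have modulus at most $K^2d\,\omega(\log(r/s))^{1-n}$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be this family, and $\Gamma'$ the family of paths in $\B$ from $D(b,s)$ to $\widehat J$. By (F1), every path of $f\Gamma$ has a lift in $\Gamma'$. Thus $\Mod\Gamma\le Kd\Mod f\Gamma'\le K^2d\Mod\Gamma'$, and the paths of $\Gamma'$ cross a shell with radii $s$ and $r$.
\end{proof}

The next lemma is the usual cohomological form of Smith's argument.

\begin{lemma}\label{lem:smith}
Let a group $G$ of prime order $p$ act on a space $Z$. Suppose that $U\subseteq Z$ is an invariant $n$-manifold on which $G$ acts freely, and that the inclusion $U\to Z$ is a homotopy equivalence. Then $G$ has no fixed point in $Z$.
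\end{lemma}

\begin{proof}
The map $U\times_GEG\to Z\times_GEG$ of bundles over $BG$ is a weak equivalence, and its source is weakly equivalent to the $n$-manifold $U/G$. Hence $H^j(Z\times_GEG;\mathbb F_p)=0$ for $j>n$. A fixed point would make $BG$ a retract of $Z\times_GEG$, whereas $H^j(BG;\mathbb F_p)\ne0$ for all $j$.
\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:fibers}}

\begin{proof}
(i) By properness, the preimage of a small ball about $f(x)$ lies in a small neighborhood of the fiber of $x$. So (F1) shows that $F$ is continuous on $\B$.

Let $J=\overline{B(0,1/2)}$, so that $\widehat J$ is a compact subset of $\B$. A component of $\widehat{D(b,s)}$ of diameter greater than $\varepsilon$ contains an arc $J'$ of diameter greater than $\varepsilon$. By Lemma~\ref{lem:modulus} and the Loewner bound, this is impossible for small $s$. So the diameters of these components tend to zero with $s$. For $x,x'\in D(b,s)$, the tuples $F(x)$ and $F(x')$ have equally many entries in each component. Hence $F$ has a limit at every $b\in\Sp$, and extends continuously.

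The relations $x\in F(x)$, and $F(x')=F(x)$ for $x'\in F(x)$, pass to the limit. If $F(b)$ had an entry $x\in\B$, then $b\in F(x)\subset\B$, which is absurd.\medskip

We record a consequence. For $x$ near $b$, let $F_b(x)$ consist of the $m(b)$ entries of $F(x)$ near $b$. Let $U_s$ be the component of $\widehat{D(b,s)}$ containing $D(b,s)$, and $V_s=f(U_s)$. The sets $U_s$ shrink to $b$. Counting the entries of $F(x)$ in $U_s$ as $x\to b$, we find that
\begin{equation}\label{eq:local}
f:U_s\to V_s\text{ is proper of degree }m(b)\text{ for all small }s.
\end{equation}

(ii) If $x_j\in B_f$ and $x_j\to b$, then $x_j$ is repeated in $F(x_j)$, so $b$ is repeated in $F(b)$.

Conversely, let $b\notin\overline{B_f}$. For small $s$, the map \eqref{eq:local} is a proper local homeomorphism, and so a covering with $m(b)$ sheets. Fix such an $s$. Comparing numbers of sheets gives $U_u=U_s\cap f^{-1}(V_u)$ for all $u<s$. Choose $s'<s$ with $U_{s'}\subseteq D(b,s)$.

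Let $x,x'\in U_{s'}$ have the same image. As $D(b,s)$ is convex, $f:D(b,s)\to V_s$ lifts to a map $g:D(b,s)\to U_s$ with $g(x)=x'$. It sends $U_{s'}$ into $U_s\cap f^{-1}(V_{s'})=U_{s'}$. An endomorphism of a finite connected covering is a deck transformation. Thus the deck group of $U_{s'}\to V_{s'}$ has order $m(b)$.

This group preserves each $U_u$ with $u<s'$. Its action therefore extends continuously to $Z=U_{s'}\cup\{b\}$, fixing $b$. The homotopy
\[
(x,u)\mapsto\big(1-u\max(0,s'/2-|x-b|)\big)x,\qquad 0\le u\le1,
\]
preserves both $Z$ and $U_{s'}$, and at $u=1$ maps $Z$ into $U_{s'}$. So the inclusion is a homotopy equivalence. By Lemma~\ref{lem:smith}, the deck group has no element of prime order, and $m(b)=1$.
\end{proof}

\subsubsection*{Branches}

Suppose that $x$ and $x'$ each occur once in $F(x)$. Sending a point $y$ near $x$ to the entry of $F(y)$ near $x'$ defines a continuous map, which we call a \textbf{branch}. It is a local homeomorphism of $\overline\B$, its inverse being the branch from $x'$ to $x$. Inside $\B$ it is locally of the form $f^{-1}\circ f$, and so is sense-preserving and $K^2$-quasiconformal. By (F3), the restrictions of branches to $\Sp$ are sense-preserving and uniformly quasiconformal.

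\begin{lemma}\label{lem:simple}
For some $b\in\Sp$, the tuple $F(b)$ has $d$ distinct entries.
\end{lemma}

\begin{proof}
Choose $b\in\Sp$ maximizing the number of distinct entries. Every entry of $F(b)$ is also a maximizer, so it suffices to show that $m(b)=1$. By maximality, $F_b(a)=(a,\dots,a)$ for all $a\in\Sp$ near $b$.

Fix a small $s$. For $x\in\overline{U_s}$, let $G(x)$ be the average of the entries of $F_b(x)$. Then $G$ is continuous, and is the identity on $\overline{U_s}\cap\Sp$. Since $b$ is an extreme point of $\overline\B$ and $x\in F_b(x)$, the segment from $x$ to $G(x)$ contains $b$ only if $x=b$. By compactness, there is a $u\in(0,s)$ such that this segment misses $W=D(b,u)$ for every $x\in\overline{U_s}\setminus D(b,s)$. Hence $G:G^{-1}(W)\to W$ is proper, and the straight-line homotopy to the identity shows that it has degree one.

On $U_s$ we have $G=\mu\circ f$ for a continuous map $\mu:V_s\to\B$, and $\mu:\mu^{-1}(W)\to W$ is then proper. By \eqref{eq:local}, $f:G^{-1}(W)\to\mu^{-1}(W)$ has degree $m(b)$ over every component. So $m(b)$ divides one.
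\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:rational}}

\begin{proof}
Let $\Sp_0\subseteq\Sp$ be the open set on which $F$ has $d$ distinct entries. It is non-empty by Lemma~\ref{lem:simple}. At almost every $b\in\Sp_0$, define an ellipse by pulling back a circle under the derivative of the branch from $b$ to the lexicographically smallest entry of $F(b)$. Use circles off $\Sp_0$. Countably many branches represent all the germs involved, so this field is measurable. It has bounded eccentricity, and by the chain rule it is invariant under all branches. By (F4), after precomposing $f$ with a quasiconformal homeomorphism $\Psi$ of $\B$, we may assume that all branches are conformal on $\Sp_0$.

Near any $b\in\Sp$, choose a coordinate in which the entries $w_1,\dots,w_d$ of $F$ are finite. The function $\prod_{i\ne j}(w_i-w_j)$ is continuous, and holomorphic where it does not vanish. By Rad\'o's theorem it is holomorphic. As $\Sp$ is connected and $\Sp_0\ne\varnothing$, the set $\Sp\setminus\Sp_0$ is finite.

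Choose $a,a'\in\Sp_0$ with $F(a)\ne F(a')$, and a M\"obius transformation $\chi$ with zero $a$ and pole $a'$. Put
\[
R(b)=\prod_{w\in F(b)}\chi(w).
\]
No tuple $F(b)$ contains both $a$ and $a'$, so $R$ is a continuous map to the Riemann sphere. It is meromorphic on $\Sp_0$, and hence rational. Its zeros are the $d$ entries of $F(a)$, and they are simple, so $R$ has degree $d$. Since $R$ is constant on $F(b)$, we get $F(b)=R^{-1}(R(b))$ on $\Sp_0$, and by continuity on all of $\Sp$.

Thus $m(b)$ is the local degree of $R$, and the displayed identity in the theorem is the Riemann--Hurwitz formula. The last claim follows from Theorem~\ref{thm:fibers}(ii) and $m(b)\le d$.
\end{proof}

\subsection{Mapping Results and Proofs}\label{app:mapping}

Let $n=3$ and $d\ge2$. From now on $C$ denotes a constant, which may depend on $f$ and change from line to line, and $\asymp$ denotes equality up to such a factor.

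\subsubsection*{The Model Map}

Near each critical point of $R$, choose conformal coordinates in which $R(z)=z^m$ on a neighborhood of the closed unit disc, these discs being disjoint. Precompose $R$ with the quasiconformal map which equals $z|z|^{1/m-1}$ on each disc and the identity elsewhere. The result $\phi:\Sp\to\Sp$ equals $z^m/|z|^{m-1}$ on these discs. It therefore changes the length of every path by a bounded factor. Precomposing $f$ accordingly, by (F4), does not change $Y$. So we may assume that
\[
F(b)=\phi^{-1}(\phi(b))\quad\text{for all }b\in\Sp.
\]

Let $P$ be the finite, non-empty set of critical values of $\phi$, and $\delta(q)=\dist(q,P)$. Lifting paths in $\Sp\setminus P$ shows that $F$ is Lipschitz on $\Sp$. An arc joining two preimages of $q\notin P$ projects to a loop which must leave the cap of radius $\delta(q)$ about $q$. Hence
\begin{equation}\label{eq:sep}
\text{distinct points of }\phi^{-1}(q)\text{ are at least }\delta(q)/C\text{ apart.}
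\end{equation}

Define $\beta:\overline\B\to\overline\B$ by $\beta(ub)=u\phi(b)$ for $b\in\Sp$ and $0\le u\le1$. On $\B$, this is a proper quasiregular self-map of degree $d$. It changes both Euclidean and hyperbolic lengths by bounded factors.

\begin{lemma}\label{lem:lip}
For $b\in\Sp$ and $x\in\overline\B$, the distance between $F(x)$ and $F(b)$ is at most $C|x-b|$. Moreover, for $x,x'\in\B$:
\begin{itemize}
\item[(a)] if $f(x)=f(x')$, then $\rho(\beta x,\beta x')\le C$;
\item[(b)] if $\beta x=\beta x'$, then $\rho(x',x'')\le C$ for some $x''\in F(x)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U$ be a component of $\widehat{D(b,s)}$, of diameter $\Lambda s\le2$. For the first claim it suffices to bound $\Lambda$. The closure of $U$ contains an entry $b'$ of $F(b)$, and $U$ contains an arc $J'$ of diameter at least $\Lambda s/2$.

Suppose that $a\in\Sp$ and that $F(a)$ has an entry $a'$ with $|a'-b|\le\sqrt\Lambda s$. Then $a\in F(a')$, so $a$ lies within $C\sqrt\Lambda s$ of an entry of $F(b)$. All such points $a$ thus lie in $d$ caps of radius $C\sqrt\Lambda s$. If $\Lambda$ is large, some circle $\{a\in\Sp:|a-b'|=u\}$ with $\Lambda s/4\le u\le\Lambda s/2$ misses these caps. Pushing it slightly into $\B$ gives a continuum $J$ such that $\widehat J$ misses $B(b,\sqrt\Lambda s)$. Both $J$ and $J'$ have diameter at least $\Lambda s/5$, and $\dist(J,J')\le2\Lambda s$. The Loewner bound and Lemma~\ref{lem:modulus} give $c(3,10)\le K^2d\,\omega(\log\sqrt\Lambda)^{-2}$, which bounds $\Lambda$.

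Now write $x=(1-t)b$ and $x'=(1-t')b'$ with $b,b'\in\Sp$. If $f(x)=f(x')$, then $x'$ lies within $Ct$ of a point of $\phi^{-1}(\phi(b))$. Hence $|\beta x-\beta x'|\le Ct$ and $t'\le Ct$. By symmetry $t\asymp t'$, and (a) follows. If $\beta x=\beta x'$, then $t=t'$, and we may take $b'\in F(b)$. Some $x''\in F(x)$ lies within $Ct$ of $b'$, and we have just seen that $1-|x''|\asymp t$. This proves (b).
\end{proof}

For each $z\in Y$, choose a preimage $x$ and put $\pi(z)=\beta(x)$. By Lemma~\ref{lem:lip}(a),
\begin{equation}\label{eq:pi}
\rho\big(\pi f(x),\beta x\big)\le C\quad\text{for all }x\in\B.
\end{equation}

\subsubsection*{Proof of Proposition~\ref{prop:coarse}}

\begin{proof}
By properness, the boundary of $Y$ in $\R^3\cup\{\infty\}$ is the decreasing intersection of the closures of the connected sets $f(\{u<|x|<1\})$. It is therefore connected, and so is the complement of $Y$. The paths from $\overline{B(0,1/2)}$ to $\Sp$ have positive modulus, and so do their images. Paths from a compact set to $\infty$ have modulus zero, so $Y\ne\R^3$.\medskip

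Let $J\subset\B$ be a continuum containing $x$. By (F1) and (F2), the paths from $J$ which leave every compact subset of $\B$ have modulus comparable to that of the paths from $f(J)$ which leave every compact subset of $Y$. The complement of each domain is a non-degenerate continuum containing $\infty$. So the shell estimate and the Loewner bound in $\R^3$ show that the first modulus is small exactly when $\diam J/(1-|x|)$ is small. Likewise, the second is small exactly when $\diam f(J)/\dist(f(x),\partial Y)$ is small. Cutting paths into short pieces, we obtain two conclusions. First, $k(f(x),f(x'))\le C\rho(x,x')+C$. Second, every lift of a path of $k$-length $l$ has $\rho$-diameter at most $Cl+C$.

The second conclusion and \eqref{eq:pi} give $\rho(\pi z,\pi z')\le Ck(z,z')+C$. For the reverse inequality, let $x,x'$ be the chosen preimages of $z,z'$. Lift the geodesic from $\beta x$ to $\beta x'$ under $\beta$, starting at $x$. By Lemma~\ref{lem:lip}(b), the lift ends within bounded distance of a point of $F(x')$. The first conclusion now gives $k(z,z')\le C\rho(\pi z,\pi z')+C$.\medskip

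Finally, let $\alpha$ be a loop in a $k$-ball of radius $a$. Lift it repeatedly, each lift starting where the last one ended. Fibers are finite, so some positive power of $\alpha$ has a closed lift. By \eqref{eq:pi}, the $\beta$-image of this lift has $\rho$-diameter bounded in terms of $a$. The lift is thus a connected subset of a union of $d$ hyperbolic balls of bounded radius, and so lies in a single such ball $Q$. Hence a power of $\alpha$ contracts in the domain $f(Q)$. By (F5), so does $\alpha$. The $k$-diameter of $f(Q)$ is bounded in terms of $a$, as required.
\end{proof}

\subsubsection*{Proof of Proposition~\ref{prop:collar}}

\begin{proof}
Write $(q,t)$ for the point $(1-t)q$, where $q\in\Sp$ and $t<1$. Negative values of $t$ describe the exterior of the ball.

Let $\bar f:\overline\B\to Y^*$ be the quotient map which identifies points with the same tuple $F$. The space $Y^*\cong F(\overline\B)$ is compact and metrizable, and $\bar f$ is open because $F$ is continuous. We identify $\bar f(\B)$ with $Y$ by means of $f$, and $\bar f(\Sp)$ with $\Sp$ by means of $\phi$. Glue $\R^3\setminus\B$ to $Y^*$ along $\Sp$, delete the points $(p,t)$ with $p\in P$ and $t\le0$, and call the result $M$. Extend $\pi$ to $M$ by the identity outside $Y$.\medskip

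\emph{Step 1: charts.} Choose simply connected domains $O_1,\dots,O_N\subset\Sp\setminus P$ and $c>0$ such that the functions $\delta_i=\dist(\cdot,\Sp\setminus O_i)$ satisfy $\max_i\delta_i\ge4c\delta$. Two slit discs about each point of $P$, and finitely many further discs, suffice. Let $s_i$ be a continuous inverse of $\phi$ on $O_i$. For small $\varepsilon>0$, put
\[
W_i=\{(q,t):\delta_i(q)>c\delta(q),\ t<\varepsilon\delta(q)\},
\]
and define $\gamma_i:W_i\to M$ to be the identity for $t\le0$, and $\bar f((1-t)s_i(q))$ for $t\ge0$. By \eqref{eq:pi},
\begin{equation}\label{eq:chart}
\rho(\pi\gamma_i(y),y)\le C\quad\text{for }y\in W_i\cap\B.
\end{equation}

We claim that $\gamma_i$ is injective. Let $y=(q,t)$ and $y'$ in $W_i\cap\B$ have the same image, and let $x,x'$ be the corresponding points of the source. By \eqref{eq:chart}, $|y-y'|\le C\varepsilon\delta(q)$, and so $|x-x'|\le C\varepsilon\delta(q)$. By Lemma~\ref{lem:lip}, $F(x)$ is within $C\varepsilon\delta(q)$ of $\phi^{-1}(q)$. For small $\varepsilon$, \eqref{eq:sep} forces $x=x'$.

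Thus each $\gamma_i$ is an open embedding. It is quasiconformal on $W_i\cap\B$, and by (F3) the transition maps are quasiconformal across $\Sp$. These charts, together with $Y\subset\R^3$, form a finite quasiconformal atlas on $M$.

There is also a $c'>0$ such that
\begin{equation}\label{eq:cover}
z\in Y,\quad\delta_i(q)>2c\delta(q),\quad|\pi z-q|<c'\delta(q)\quad\Longrightarrow\quad z\in\gamma_i(W_i).
\end{equation}
Indeed, by lifting under $\beta$, the chosen preimage of $z$ lies within $Cc'\delta(q)$ of a point of $\phi^{-1}(q)$. By Lemma~\ref{lem:lip}, some preimage of $z$ lies within $Cc'\delta(q)$ of $s_i(q)$. For small $c'$, that preimage has the form $(1-t')s_i(q')$ with $(q',t')\in W_i$.\medskip

\emph{Step 2: pushing the exterior inward.} Fix a small $\eta\in(0,\varepsilon/2)$. Put $\lambda_i=\eta\max(\delta_i-2c\delta,0)$ and $\lambda=\sum_i\lambda_i$, so that $2c\eta\delta\le\lambda\le1/4$. The formula
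\[
v_i(q,t)=
\begin{cases}
(q,\,t+\lambda_i(q)) & t\le0,\\
(q,\,t/2+\lambda_i(q)) & 0\le t\le2\lambda_i(q),\\
(q,\,t) & t\ge2\lambda_i(q)
\end{cases}
\]
defines a bi-Lipschitz homeomorphism of $\R^3$. Off the rays through $P$, its support lies in $W_i$ and has closed image in $M$. So $\gamma_iv_i\gamma_i^{-1}$ extends by the identity to a quasiconformal homeomorphism $\tau_i$ of $M$.

The composition $\tau=\tau_N\circ\cdots\circ\tau_1$ sends $(q,t)$ to $(q,t+\lambda(q))$ whenever $t\le-\lambda(q)$. It maps the set of these points onto $M\setminus Y$, and so maps the rest of $M$ onto $Y$. Hence
\[
\gamma(q,t)=\tau\big(q,t-\lambda(q)\big),\qquad0<t<\lambda(q),
\]
is a quasiconformal embedding into $Y$. Let $X$ be the union of the radii ending in $P$. Points with $t\ge2c\eta\delta(q)$ lie within some fixed hyperbolic distance $r$ of $X$. So $\gamma$ is defined wherever $\rho(y,X)>r$.\medskip

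\emph{Step 3: control.} We claim that if $z\in M$, and if both $a=(q,t)$ and $v_i(a)$ lie outside $\B$, then
\begin{equation}\label{eq:compare}
|\pi\tau_i(z)-v_i(a)|\asymp|\pi z-a|.
\end{equation}
Moving a point of $\B$ a bounded hyperbolic distance changes its Euclidean distance to any point outside $\B$ by a bounded factor. So if $z=\gamma_i(y)$, then by \eqref{eq:chart} the two sides are comparable to $|v_i(y)-v_i(a)|$ and $|y-a|$, and the claim holds.

Otherwise $\tau_i(z)=z$. If $z\notin Y$, then $v_i(z)=z=\pi z$, and the claim holds because $v_i$ is bi-Lipschitz. If $\lambda_i(q)=0$, it is trivial. In the remaining case, \eqref{eq:cover} shows that both sides are at least $|\pi z-q|\ge c'\delta(q)$, and they differ by at most $\lambda_i(q)\le\delta(q)$. This proves \eqref{eq:compare}.

Let $y=(q,t)$ be in the domain of $\gamma$, and let $q'\in\Sp\setminus P$. Apply \eqref{eq:compare} $N$ times, starting from $z=(q,t-\lambda(q))$ and $a=(q',-\lambda(q'))$. As $\lambda$ is Lipschitz, we obtain $|\pi\gamma(y)-q'|\asymp|y-q'|$. Taking $q'=q$ gives $|\pi\gamma(y)-q|\le Ct$, and taking the infimum over $q'$ gives $1-|\pi\gamma(y)|\ge t/C$. Hence $\rho(\pi\gamma(y),y)\le C$.
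\end{proof}

\subsubsection*{Finitely Many Models}

The proof of Proposition~\ref{prop:fill} makes infinitely many topological extensions. The following lemma lets us make them uniformly.

\begin{lemma}\label{lem:models}
Let $O\subseteq\R^3$ be open, $Q\subset O$ compact, and $\varepsilon>0$. Let $\mathcal E$ be a relatively compact subset of the space of embeddings $O\to\R^3$. Then $\mathcal E$ splits into finitely many classes such that, for $e_0,e$ in one class, some homeomorphism $h$ of $\R^3$ satisfies $h\circ e_0=e$ on $Q$ and moves points by less than $\varepsilon$. These homeomorphisms and their inverses can be chosen with a common modulus of continuity.
\end{lemma}

\begin{proof}
For $e_*$ in the closure of $\mathcal E$, apply (F6) to $e\circ e_*^{-1}$. On a compact neighborhood of $e_*$ in that closure, we get a continuous family of homeomorphisms $h_e$ with $h_e\circ e_*=e$ on $Q$, each moving points by less than $\varepsilon/2$. This family is compact, so it and the family of its inverses are uniformly equicontinuous. Cover the closure by finitely many such neighborhoods, and take $h=h_e\circ h_{e_0}^{-1}$.
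\end{proof}

\subsubsection*{Proof of Proposition~\ref{prop:fill}}

\begin{proof}
Call an injective map from a subset of $\B$ into $Y$ \textbf{uniform} if it and its inverse are uniformly continuous for $\rho$ and $k$. The metric $\rho$ is comparable to the quasihyperbolic metric of $\B$. So by (F7), it suffices to find a uniform homeomorphism $\B\to Y$.

To \textbf{rescale} at $z\in Y$ is to apply a similarity taking $z$ to $0$ and $\dist(z,\partial Y)$ to $1$. The $k$-ball of radius $a$ about $z$ then lies in $B(0,e^a)$, at distance at least $e^{-a}$ from the boundary. On this ball, $k$ and the Euclidean metric are uniformly equivalent, with moduli depending only on $a$. Note also that a controlled map distorts distances by at most multiplicative and additive constants.\medskip

\emph{Step 1: $\gamma$ is uniform on $\{\rho(\cdot,X)\ge r+1\}$.} Take any sequence $y_j$ in this set. Move $y_j$ to the origin by a hyperbolic isometry, and rescale at $\gamma(y_j)$. Along a subsequence, the images of $X$ converge locally to an isometric copy of $X$, to a geodesic, or to the empty set. In each case, the points at distance more than $r$ from the limit form a hyperbolically unbounded domain.

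On this domain the rescaled maps are locally bounded and uniformly quasiconformal. They keep distant points apart, so by (F3) they subconverge to an embedding. It follows that, for $y_j'$ in the same set, $\rho(y_j,y_j')\to0$ if and only if $k(\gamma y_j,\gamma y_j')\to0$.\medskip

\emph{Step 2: extending across the tubes.} Let $o\in X$ be far from the origin. Consider the circle of radius $r+1$ about $o$, in the hyperbolic plane orthogonal to $X$. Its $\gamma$-image has bounded $k$-diameter. By uniform simple connectivity, this image contracts in a set whose $\pi$-image lies within some distance $r_1$ of $o$, with $r_1$ independent of $o$. Fix $r'>r+2$ so large that $\pi\gamma$ maps
\[
A_0=\{y:\rho(y,X)\ge r'\}
\]
to points at distance more than $r_1$ from $X$. The contraction then misses $\gamma(A_0)$.

Let $\ell$ be a large number, to be fixed below. Let $o$ range over the points of $X$ at distances $\ell,2\ell,\dots$ from the origin. Near $o$, the set $\{\rho(\cdot,X)\le r'\}$ is a round tube. Its part which projects to within distance $1$ of $o$ on the axis is a cylinder $\Delta\times[-1,1]$, which we call a \textbf{wall}. All walls are isometric. Mark corresponding base points on their sides $\partial\Delta\times[-1,1]$.

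Let $V$ be the open $k$-ball of radius $a_1$ about the image of the base point of a wall, and put $W=V\setminus\gamma(\operatorname{int}A_0)$. The set $\gamma(A_0)$ is closed in $Y$, because $\gamma$ is controlled. So $W$ is a three-manifold with boundary $V\cap\gamma(\partial A_0)$. For a suitable $a_1$, independent of $o$ and $\ell$, the restriction of $\gamma$ to the side of the wall is null-homotopic in $W$: first shrink it to the circle of radius $r+1$, and then use the contraction above. By Dehn's lemma, $\gamma|_{A_0}$ extends to an embedding of the union of $A_0$ and this wall, which sends the wall into $V$.\medskip

\emph{Step 3: making these extensions uniform.} Put $a_2=2a_1+1$. Choose $r_2$ so large that the compact set $Q=\{y\in A_0:\rho(y,o)\le r_2\}$ contains the side of the wall and all points of $A_0$ within distance $1$ of the wall, and that $\gamma(A_0\setminus Q)$ is at $k$-distance at least $a_2+1$ from the image of the base point. Then fix $\ell$ so large that the ball of radius $r_2+1$ about $o$ meets only one tube, and that the images of distinct base points are at least $2a_2+1$ apart.

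Identify all walls by hyperbolic isometries, and rescale at the images of their base points. By Step 1, the resulting copies of $\gamma$, restricted to a fixed neighborhood of $Q$, form a relatively compact family of embeddings. Apply Lemma~\ref{lem:models} with a small $\varepsilon$. By the Arzel\`a--Ascoli theorem, we may refine the classes so that, within each class, the functions measuring distance to the complement of the rescaled domain differ by less than $\varepsilon$ on $B(0,e^{a_1})$.

Use the extension of Step 2 for one wall in each class, and transport it to the other walls by the homeomorphisms $h$. Within a class, a path from $0$ of quasihyperbolic length at most $a_1$ in one rescaled domain has length at most $2a_1$ in any other. Moreover, $h$ moves points by less than $\varepsilon$. So for small $\varepsilon$, each wall is mapped into $Y$, within $k$-distance $a_2$ of the image of its base point.

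Let $A$ be the union of $A_0$ and all the walls, and $\gamma':A\to Y$ the resulting controlled map. On the union of a wall and its set $Q$, the rescaled map is one of finitely many embeddings followed by some $h$. Hence $\gamma'$ is uniform on these sets, with common moduli. The image of a wall is at distance at least $1$ from $\gamma(A_0\setminus Q)$ and from the images of the other walls. Together with Step 1, this shows that $\gamma'$ is uniform on $A$.\medskip

\emph{Step 4: filling the cells.} From $\{\rho(\cdot,X)\le r'+1\}$, remove the open slices of the tubes which project to within distance $1/2$ of the points $o$. What remains is a locally finite family of disjoint closed topological balls, which we call \textbf{cells}. One is star-shaped about the origin, and the others are mutually isometric cylinders. The cells cover $\B\setminus A$, and their boundaries are bicollared spheres in the interior of $A$. The complement $G$ of their union is connected.

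For each cell $Z$, the sphere $\gamma'(\partial Z)$ bounds a closed ball $Z'\subset\R^3$, by (F5). The complement of $Y$ is connected, contains $\infty$, and misses this sphere, so $Z'\subset Y$. The set $\gamma'(G)$ is connected, misses the sphere, and is not relatively compact in $Y$, so it lies outside $Z'$. The other spheres lie in its closure, and therefore the balls $Z'$ are pairwise disjoint.

Extend $\gamma'|_{\partial Z}$ to a homeomorphism $Z\to Z'$ for the central cell, and for one cylinder in each class given by Lemma~\ref{lem:models} with $Q=\partial Z$. Transport these extensions to the other cylinders by the maps $h$. The ball $Z'$ has the same Euclidean diameter, and the same distance from $\partial Y$, as its boundary. So these connected sets have bounded $k$-diameter, and the extensions are uniform, with common moduli.

Together with $\gamma'|_{\overline G}$, they define a continuous, injective, controlled map $\Phi:\B\to Y$. Its image is open by invariance of domain, and closed because $\Phi$ is controlled. So $\Phi$ is a homeomorphism. Cut any short path in $\B$ at its first and last points in $\overline G$, if it has any. Consecutive points among these and the endpoints lie in a common cell or both in $\overline G$. Hence $\Phi$ is uniformly continuous. The same argument in $Y$ applies to $\Phi^{-1}$.
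\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:main}}

A quasiconformal map is proper and quasiregular. Conversely, let $f$ be proper and quasiregular. If $d=1$, then $f$ is quasiconformal. If $d\ge2$, then Propositions~\ref{prop:coarse}, \ref{prop:collar} and~\ref{prop:fill} show that $Y$ is a quasiball.\qed

\subsection{Even-Dimensional Results}

\subsubsection*{Proof of Theorem~\ref{thm:even}}

\begin{proof}
By Theorem~\ref{thm:fibers}(ii), the set $E=\overline{B_f}\cap\Sp$ equals $\{b\in\Sp:m(b)\ge2\}$. Suppose that $\mathcal H^1(E)=0$ but $E\ne\varnothing$. Choose $b\in E$ minimizing $m=m(b)$, and let $O\subset\Sp$ be a small open cap about $b$.

Let $a\in O$. If an entry of $F_b(a)$ lies in $E$, then by minimality it occurs $m$ times, so it equals $a$. Thus $F_b(a)=(a,\dots,a)$ for $a\in E$, while for $a\notin E$ the tuple consists of $m$ distinct points outside $E$. Since $n\ge4$, we have $\mathcal H^{n-3}(E)=0$, and $O\setminus E$ is simply connected by (F9). So on $O\setminus E$ we may write $F_b=(g_1,\dots,g_m)$, where each $g_i$ is continuous and locally a branch. Each $g_i$ extends continuously by the identity on $E\cap O$.

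Let $V$ be the component containing $b$ of the open set $\{a\in O:F_b(a)\subset O\}$. As $F_b\circ g_i=F_b$ there and $g_i(b)=b$, each $g_i$ maps $V$ into itself. The set $V\setminus E$ is connected, so a continuous selection from $F_b$ on it is determined by its value at one point. Hence every composition $g_i\circ g_j$ is again one of the maps $g_1,\dots,g_m$, and for each $j$ one of these compositions is the identity. The maps $g_i$ therefore form a group of order $m\ge2$ of sense-preserving homeomorphisms of $V$.

An element of prime order has fixed point set $E\cap V$. As $V$ has odd dimension $n-1$, (F8) shows that the component of $E\cap V$ containing $b$ has odd dimension. It is thus a connected set with more than one point, and so has positive length. This is a contradiction.

Hence $E=\varnothing$, and $B_f$ is compact. By Zhong (2026, Theorems 1 and 2), a proper quasiregular map of the ball in dimension $n\ge4$ with compact branch set is a homeomorphism onto its image.
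\end{proof}

\end{document}
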